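\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Self-Similar Singularity of Schr\"odinger Maps]{Self-Similar Singularity of Schr\"odinger Maps into the Hyperbolic Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Schr\"odinger maps into the hyperbolic plane can become singular in finite time, starting from smooth data of finite energy. For $3\le d\le 9$ we construct an infinite discrete family of smooth self-similar profiles, whose scaling exponents are selected by a condition at infinity. These profiles lead to blow-up on $\R^d$ for $3\le d\le9$, and on $\T^d$ for all $d\ge3$, with any complete oriented hyperbolic surface as the target.
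\end{abstract}
\maketitle

\section{Introduction and Main Results}

A basic question in the theory of geometric dispersive equations is whether negative curvature of the target keeps Schr\"odinger maps smooth. For the harmonic map heat flow it does so in every dimension \cite{ES}. We refer to the survey \cite{Ding} for background on the Schr\"odinger flow. In this paper we show that for this flow the answer is negative as soon as the dimension is at least three.

Let $M$ be $\R^d$ or $\T^d=\R^d/\mathbb Z^d$. A Schr\"odinger map from $M$ to a K\"ahler manifold with complex structure $J$ is a solution of $u_t=J\sum_j\nabla_j\partial_ju$. For the round sphere this is the Landau--Lifshitz equation. For the upper half-plane $\Hy$ with the metric $|dz|^2/(\im z)^2$ it reads
\begin{equation}\label{sm}
 z_t=i\Delta z-\frac{\nabla z\cdot\nabla z}{\im z},
\end{equation}
where the dot product is bilinear. The length of the gradient is $|\nabla u|=|\nabla z|/\im z$. The energy $\int|\nabla u|^2$ is conserved. It is critical for $d=2$ and supercritical for $d\ge3$.

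Smooth data have a unique local solution \cite{DW,McG}, and data that are small in the critical norm have a global one \cite{BIKT,Li}. For $d=2$ and the sphere, singular solutions were constructed by Merle, Rapha\"el and Rodnianski \cite{MRR} and by Perelman \cite{Per}. These solutions concentrate a nonconstant harmonic map of finite energy. There is no such map into $\Hy$, and equivariant solutions of \eqref{sm} with finite energy are global when $d=2$ \cite{BIKT2}. Self-similar solutions that lose regularity are known for the sphere and for complex projective spaces \cite{GSZ,DTZ}, but their energy is infinite. To our knowledge, no singularity arising from smooth data of finite energy was known for a negatively curved target in any dimension, nor on $\R^d$ with $d\ge3$ for any target.

The closest results concern the supercritical defocusing Schr\"odinger equation with a power nonlinearity. For that equation blow-up was proved by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, and recently at the self-similar rate in \cite{OAI,BCGS}. These results do not cover \eqref{sm}.

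The dilations $z\mapsto cz$, $c>0$, are isometries of $\Hy$. We combine them with the scaling of the equation and use the ansatz
\begin{equation}\label{ansatz}
 z(t,x)=(T-t)^kZ(\xi),\qquad \xi=\frac{|x|}{\sqrt{T-t}},\qquad Z=X+iY,\quad Y>0.
\end{equation}
The exponent $k>0$ is not fixed by dimensional analysis. The profile has to satisfy
\begin{equation}\label{profile}
 i\Big(Z''+\frac{d-1}{\xi}Z'\Big)-\frac{(Z')^2}{Y}=\frac{\xi}{2}Z'-kZ .
\end{equation}

Our construction follows the scheme that Hou and Liu \cite{HL} devised for the Choi--Kiselev--Yao model of the 3D Euler equations. The velocity in that model is given by an integral against $dy/y$. Hou and Liu trade this integral for a differential equation together with a condition at infinity. They solve the resulting singular system by a power series at the origin, and then choose the scaling exponent so that the condition at infinity holds.

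The same integral operator is present in our problem. For a radial solution of \eqref{sm}, the derivative $q$ of the map, written in a parallel frame, satisfies \cite{CSU}
\[
 iq_t+q_{rr}+\frac{d-1}{r}q_r-\frac{d-1}{r^2}q
 =\Big(\frac12|q|^2-(d-1)\int_r^\infty\frac{|q|^2}{r'}\,dr'\Big)q .
\]
For the ansatz \eqref{ansatz}, the potential in parentheses equals $-kX/((T-t)Y)$ up to a function of time. We therefore make this quantity one of the unknowns. Put $n=d-2$, $D=\xi\,\frac{d}{d\xi}$, and
\begin{equation}\label{vars}
 P=\frac{X'}{\xi Y},\qquad G=\frac{\xi Y'}{Y},\qquad N=\frac{k\xi^2X}{Y}.
\end{equation}
Then \eqref{profile} becomes the local system
\begin{subequations}\label{sys}
\begin{align}
 DP&=(G-d)P+\tfrac12G-k,\label{sysP}\\
 DG&=N-nG-\xi^4\big(P^2+\tfrac12P\big),\label{sysG}\\
 DN&=(2-G)N+k\xi^4P.\label{sysN}
\end{align}
\end{subequations}
Here \eqref{sysP} and \eqref{sysG} are the imaginary and real parts of \eqref{profile}, and \eqref{sysN} follows from \eqref{vars}.

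At infinity this system has a mode that oscillates like $e^{-i\xi^2/4}$, and we need solutions in which it is absent. This amounts to two real conditions. We have two parameters, the exponent $k$ and the value of $X/Y$ at the origin. The observation that lets us meet the conditions is that \eqref{sm} has the explicit solution
\begin{equation}\label{explicit}
 z=(T-t)+\frac{i|x|^2}{2n},\qquad\text{that is,}\qquad k=1,\quad (P,G,N)=(0,2,2n).
\end{equation}
It does not oscillate, but it is singular at $x=0$ at all times. When $3\le d\le9$, the regular solutions of \eqref{sys} spiral around it, and every half-turn of the spiral produces a profile.

We now state the results.

\begin{Thm}\label{thmA}
Let $3\le d\le9$. There are $c>0$ and exponents
\begin{equation}\label{kj}
 k_j=1+(-1)^{j+1}\big(c+o(1)\big)\exp\Big(-\pi j\sqrt{\tfrac{d-2}{10-d}}\Big),\qquad j\to\infty,
\end{equation}
with the following property. For $k=k_j$ and $j$ large, equation \eqref{profile} has a smooth solution $Z:[0,\infty)\to\Hy$ which is an analytic function of $\xi^2$ near $0$ and satisfies
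\begin{equation}\label{Zexp}
 Z(\xi)\sim\xi^{2k}\sum_{l\ge0}\zeta_l\,\xi^{-2l}\quad\text{as }\xi\to\infty,\qquad \im\zeta_0>0.
\end{equation}
The expansion may be differentiated any number of times.
\end{Thm}

\begin{Thm}\label{thmB}
Let $3\le d\le9$, let $(k,Z)$ be one of these profiles, and let $\Sigma\subset M$ be finite and nonempty. Let $z_*:M\setminus\Sigma\to\Hy$ be smooth, equal to $\zeta_0|x-a|^{2k}$ near each $a\in\Sigma$, and, if $M=\R^d$, equal to $i$ outside a compact set. Then there are $T>0$ and a smooth solution of \eqref{sm}, with $z-i\in C([0,T);H^s(M))$ for every $s$, such that as $t\to T$:
\begin{enumerate}
\item $z(t)\to z_*$ in $C^\infty_{\rm loc}(M\setminus\Sigma)$;
\item in a fixed ball around each $a\in\Sigma$, the difference $z-(T-t)^kZ(|x-a|/\sqrt{T-t})$ and all its spatial derivatives are $O((T-t)^K)$ for every $K$;
\item $\sqrt{T-t}\,\|\nabla u(t)\|_{L^\infty}\to\max_\xi|Z'|/Y>0$.
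\end{enumerate}
\end{Thm}

Maps $z_*$ as in the theorem exist because $\Hy$ is a convex subset of $\C$. A solution on $\T^3$ is also a solution on $\T^d$ that does not depend on the remaining variables. A solution of \eqref{sm} may also be composed with any holomorphic local isometry. This gives the following.

\begin{Cor}\label{cor}
Let $S$ be a complete oriented surface of curvature $-1$, compact or not. Let $M=\R^d$ with $3\le d\le9$, or $M=\T^d$ with $d\ge3$. There is a smooth map $u_0:M\to S$, with all derivatives of $du_0$ and $du_0$ itself in $L^2$, whose Schr\"odinger flow has unbounded gradient in finite time.
\end{Cor}

On $\R^d$ the energy of $u_0$ can be made arbitrarily small by scaling. We do not treat $\R^d$ with $d\ge10$ or the round sphere, and we make no claim about stability.

Besides the scheme of \cite{HL}, we use three known ideas. The first is self-similarity modulo a symmetry of the target, which appears in the work of Christodoulou \cite{Chr} and, for the vortex filament equation, in that of Guti\'errez and Vega \cite{GV}. The second is the spiral of the Gelfand equation, described by Joseph and Lundgren \cite{JL}. Such spirals have been used to construct profiles of parabolic equations in \cite{ET,BB,CRS}. The third is to solve backward from the singular time and pass to a limit, as in Merle \cite{Merle}; see also \cite{BW}. What is new is the matching around \eqref{explicit}. The sign change that we need, whose counterpart in \cite{HL} is verified by computer, follows here from an explicit solution of the linearized system.

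The paper has the following structure. Section~\ref{near} constructs the solutions that are regular at the origin and follows them up to $\xi=1$. Section~\ref{exponents} turns the condition at infinity into an equation for the parameters, and Section~\ref{existence} solves that equation. Section~\ref{infinity} describes the resulting profiles at infinity and completes the proof of Theorem~\ref{thmA}. Section~\ref{data} proves Theorem~\ref{thmB}.

\section{The Near-field Solutions}\label{near}

From now on $3\le d\le9$, so that $0<n<8$. The polynomial $p(\gamma)=\gamma^2+n\gamma+2n$ has the nonreal roots $\gamma$ and $\bar\gamma$, where
\[
 \gamma=-\frac n2+i\nu,\qquad \nu=\frac12\sqrt{n(8-n)}>0 .
\]

We write $\xi=\lambda\sigma$, with $\lambda$ a parameter. In the variable $\sigma$ the system \eqref{sys} keeps its form, with $D=\sigma\frac{d}{d\sigma}$ and with $\xi^4$ replaced by $\lambda^4\sigma^4$. In this form it also makes sense for $\lambda=0$.

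\begin{Thm}\label{series}
For $\lambda\in[0,1]$ and $k\in[\frac12,2]$ the system has a solution $(P,\sigma^2\hat G,\sigma^2\hat N)$ with $\hat N(0)=1$, where $P,\hat G,\hat N$ are power series in $\sigma^2$ that converge for $\sigma^2\le\frac1{10}$. The solution depends continuously on $(\lambda,k)$.
\end{Thm}

\begin{proof}
Put $h=\sigma^2$, so that $Dh^j=2jh^j$. The equations are equivalent to
\begin{align*}
 P&=(D+d)^{-1}\big[-k+h\hat G(P+\tfrac12)\big],\\
 \hat G&=(D+d)^{-1}\big[\hat N-\lambda^4h(P^2+\tfrac12P)\big],\\
 \hat N&=1+D^{-1}\big[h(k\lambda^4P-\hat G\hat N)\big].
\end{align*}
We work in the Banach algebra of real power series with the norm $\|\sum c_jh^j\|=\sum|c_j|10^{-j}$. The operator $(D+d)^{-1}$ has norm at most $\frac13$. The operator $D^{-1}$ has norm $\frac12$ on series without constant term. If the three unknowns have norm at most $2$, the right-hand sides have norm at most $\frac56$, $\frac56$ and $\frac75$. On this set the map has Lipschitz constant at most $\frac12$ for the maximum of the three norms. The contraction principle with parameters proves the theorem.
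\end{proof}

We call this the near-field solution. To compare it with \eqref{explicit}, put
\[
 v=(v_1,v_2,v_3)=(P,\;G-2,\;N-2n),\qquad \kappa=k-1 .
\]
Then \eqref{sys} takes the form
\begin{equation}\label{veq}
 Dv=(A_0+\xi^4A_1)v-\kappa e_1+R,\qquad |R|\le C(|v|^2+\kappa^2)\quad\text{for }\xi\le1,
\end{equation}
where $e_1=(1,0,0)$ and
\[
 A_0=\begin{pmatrix}-n&\frac12&0\\0&-n&1\\0&-2n&0\end{pmatrix},\qquad
 A_1=\begin{pmatrix}0&0&0\\-\frac12&0&0\\1&0&0\end{pmatrix}.
\]
The eigenvalues of $A_0$ are $-n$, $\gamma$ and $\bar\gamma$. An eigenvector for $\gamma$ is $e_\gamma=(1,\,2(\gamma+n),\,2(\gamma+n)^2)$.

\begin{Lem}\label{spiral}
For $\lambda=0$ and $k=1$ the near-field solution exists for all $\sigma>0$. There is a complex number $B_*\ne0$ such that
\[
 v=\re\big(B_*\sigma^\gamma e_\gamma\big)+o(\sigma^{-n/2})\qquad\text{as }\sigma\to\infty .
\]
\end{Lem}

\begin{proof}
The last two equations decouple and become $DG=N-nG$, $DN=(2-G)N$. This is the radial Gelfand equation $\Delta\varphi=e^{-\varphi}$, with $G=D\varphi$ and $N=\sigma^2e^{-\varphi}$. We have $N>0$ along the solution, and
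\[
 D\Big(\frac12(G-2)^2+N-2n\log N\Big)=-n(G-2)^2 .
\]
The function being differentiated has compact sublevel sets in $\{N>0\}$, so $(G,N)$ is defined for all $\sigma$. The only invariant subset of $\{G=2,\ N>0\}$ is the equilibrium $(2,2n)$. By LaSalle's principle, $(G,N)$ converges to it.

In a suitable complex linear coordinate $\omega$ centered at the equilibrium, $D\omega=\gamma\omega+O(|\omega|^2)$. Our solution is not constant, so $\omega$ never vanishes. Since $\omega\to0$, we first get $|\omega|\le C\sigma^{-n/4}$. Then $D\log(\sigma^{-\gamma}\omega)=O(\sigma^{-n/4})$ is integrable against $d\sigma/\sigma$, so $\sigma^{-\gamma}\omega$ has a nonzero limit. This proves the claim for $v_2$ and $v_3$.

The equation for $P$ is linear and can be written as $D(\sigma^nP)=\sigma^n(\frac12v_2+v_2P)$. Gronwall's inequality gives $P=O(\sigma^{-n/2})$, so $v_2P=O(\sigma^{-n})$. One more integration gives $P=\re(B_*\sigma^\gamma)+o(\sigma^{-n/2})$.
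\end{proof}

Next we solve the linearized system
\begin{equation}\label{lin}
 Dv=(A_0+\xi^4A_1)v-\kappa e_1 .
\end{equation}
Its first two equations give $v_2=2(D+n)P+2\kappa$ and $v_3=(D+n)v_2+\frac12\xi^4P$. The third then becomes
\[
 p(D)(D+n)P+\frac{\xi^4}{4}(D+2)P=-2n\kappa .
\]
For a series $P=\sum_{j\ge0}c_j\xi^{a+4j}$, this leads to the recurrence
\[
 p(a+4j+4)\,(a+4j+4+n)\,c_{j+1}=-\tfrac14(a+4j+2)\,c_j .
\]
The lowest order term is consistent with the choice $a=\gamma$, $\kappa=0$, $c_0=1$, and with the choice $a=0$, $\kappa=1$, $c_0=-1/n$. These two choices give
\begin{align}
 P_\gamma&=\xi^\gamma\,{}_1F_2\Big(\frac{\gamma+2}{4};\ 1+\frac{\gamma+n}{4},\ 1+\frac{i\nu}{2};\ -\frac{\xi^4}{64}\Big),\label{Pg}\\
 P_0&=-\frac1n\,{}_2F_3\Big(1,\frac12;\ 1+\frac n4,\ 1-\frac\gamma4,\ 1-\frac{\bar\gamma}{4};\ -\frac{\xi^4}{64}\Big).\label{P0}
\end{align}
Let $v_\gamma$ and $v_0$ be the corresponding solutions of \eqref{lin}. The solution $v_0$ is real and bounded on $(0,1]$, and $v_\gamma=\xi^\gamma(e_\gamma+O(\xi^4))$ as $\xi\to0$.

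\begin{Thm}\label{extend}
Fix $K>0$, and let $k=1+\lambda^{n/2}\hat\kappa$ with $|\hat\kappa|\le K$. For small $\lambda>0$ the near-field solution exists on $0<\xi\le1$, and its value at $\xi=1$ is continuous in $(\lambda,\hat\kappa)$. As $\lambda\to0$, uniformly in $\hat\kappa$,
\begin{equation}\label{vone}
 v(1)=\lambda^{n/2}\Big[\re\big(B_*\lambda^{-i\nu}v_\gamma(1)\big)+\hat\kappa\,v_0(1)+o(1)\Big].
\end{equation}
\end{Thm}

\begin{proof}
The matrix $A_0$ is diagonalizable, and its eigenvalues have real part at most $-n/2$. Moreover $\xi^4$ is integrable against $d\xi/\xi$ on $(0,1]$. By Gronwall's inequality, the propagator of $A_0+\xi^4A_1$ from $\xi'$ to $\xi$ has norm at most $C(\xi'/\xi)^{n/2}$ when $0<\xi'\le\xi\le1$. Define
\[
 r=v-\kappa v_0-\re\big(B_*\lambda^{-\gamma}v_\gamma\big).
\]
By \eqref{veq} and \eqref{lin}, $Dr=(A_0+\xi^4A_1)r+R$.

Fix a large $L$. By Theorem~\ref{series} and continuous dependence, the solution exists up to $\sigma=L$ for small $\lambda$. As $\lambda\to0$ it converges there to the solution of Lemma~\ref{spiral}. At the same time $\kappa\to0$ and $\lambda^{-\gamma}v_\gamma(L\lambda)\to L^\gamma e_\gamma$. Hence
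\[
 \limsup_{\lambda\to0}\ L^{n/2}|r(L\lambda)|\le\delta(L),\qquad\text{where }\delta(L)\to0\text{ as }L\to\infty .
\]

Suppose that $|r|\le(\lambda/\xi)^{n/2}$ on an interval $[L\lambda,\xi_1]$ with $\xi_1\le1$. On this interval $|v|+|\kappa|\le C(\lambda/\xi)^{n/2}$, and so $|R|\le C(\lambda/\xi)^n$. Duhamel's formula gives
\[
 |r(\xi)|\le C\Big(\frac\lambda\xi\Big)^{n/2}\Big(L^{n/2}|r(L\lambda)|+L^{-n/2}\Big),
\]
with $C$ independent of $L$ and $\lambda$. If $L$ is large and $\lambda$ is then small, this improves the assumed bound. So the solution and the estimate extend to $\xi=1$. Letting $\lambda\to0$ and then $L\to\infty$, we obtain $r(1)=o(\lambda^{n/2})$. This is \eqref{vone}, because $\lambda^{-\gamma}=\lambda^{n/2-i\nu}$. Continuity follows from Theorem~\ref{series} and continuous dependence.
\end{proof}

\section{The Condition on the Scaling Exponent}\label{exponents}

In this section we construct the solutions of \eqref{sys} that do not oscillate at infinity. We then define a function whose zeros are the parameters for which the near-field solution is one of them.

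Introduce a real unknown $m$ and a complex unknown $f$ by
\[
 m=-\xi^{-2}N,\qquad W=\xi^2P+iG,\qquad f=W+2m-2ik .
\]
A direct computation turns \eqref{sys} into
\begin{equation}\label{far}
 Df=-\frac{i\xi^2}{2}f+\Phi(k,f,m),\qquad Dm=\Psi(k,f,m),
\end{equation}
where
\[
 \Psi=-k\re f-m\im f,\qquad \Phi=-(n+i\re W)W+2\Psi .
\]
Since $W=f-2m+2ik$, both $\Phi$ and $\Psi$ are polynomials in $k$, $m$, $\re f$ and $\im f$.

For each real $\mu$ the system \eqref{far} has a unique formal solution
\begin{equation}\label{formal}
 f\sim\sum_{j\ge1}f_j\xi^{-2j},\qquad m\sim\mu+\sum_{j\ge1}m_j\xi^{-2j}.
\end{equation}
Indeed, the coefficient of $\xi^{-2j}$ in the first equation determines $f_{j+1}$ from the earlier coefficients. Since $\Psi$ is linear in $f$, the coefficient of $\xi^{-2j-2}$ in the second equation then determines $m_{j+1}$. All coefficients are polynomials in $(k,\mu)$.

\begin{Thm}\label{farthm}
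For $(k,\mu)$ near $(1,0)$, the system \eqref{far} has a solution on $[1,\infty)$ with the asymptotic expansion \eqref{formal}. The solution is $C^1$ in $(k,\mu)$ and equals \eqref{explicit} when $(k,\mu)=(1,0)$. The expansion may be differentiated once in $(k,\mu)$, and any number of times in $\xi$.
\end{Thm}

\begin{proof}
Write $U=(f,m)$ and $\mathcal N=(\Phi,\Psi)$, and restrict to $|k-1|\le1$, $|\mu|\le1$. Let $\Lambda$ be a Lipschitz constant of $\mathcal N$ with respect to $U$ on $\{|U|\le3\}$.

Fix an integer $J\ge\Lambda+1$, and let $U^J$ be the sum of the terms with $j\le J$ in \eqref{formal}. It satisfies \eqref{far} up to a residual $e^J$, with $|e^J|\le C_J\xi^{-2J}$ for $\xi\ge1$. Choose $\xi_J\ge1$ so that $|U^J|\le2$ and $C_J\xi^{-2J}\le1$ for $\xi\ge\xi_J$. Then $U^J+r$ solves \eqref{far} if
\[
 r(\xi)=-\int_\xi^\infty\operatorname{diag}\big(e^{i(\eta^2-\xi^2)/4},1\big)\Big[\mathcal N(U^J+r)-\mathcal N(U^J)-e^J\Big](\eta)\,\frac{d\eta}{\eta}.
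\]
We use the norm $\sup_{\xi\ge\xi_J}\xi^{2J}|r|$, in which the integration gains a factor $1/(2J)$. The right-hand side maps the ball of radius $C_J$ into the ball of radius $C_J/2$, with Lipschitz constant at most $\frac12$. It is polynomial in $r$ and in $(k,\mu)$. So it has a fixed point, which is a $C^1$ function of $(k,\mu)$ with values in this weighted space.

Suppose that two solutions have the limit $(0,\mu)$ and that their difference $r$ is $O(\xi^{-2J})$. The term $-\frac{i}{2}\xi^2f$ does not affect the modulus of $r$, so $\xi^\Lambda|r|$ is nondecreasing for large $\xi$. It also tends to zero, and hence $r=0$. Thus all large $J$ give the same solution, and the expansion holds to all orders, together with its first derivatives in $(k,\mu)$. By \eqref{far} and induction, $D^l(U-U^J)=O(\xi^{2l-2J})$. Since $J$ is arbitrary, the expansion can be differentiated in $\xi$ as often as we like.

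The solution \eqref{explicit} has $m=-2n\xi^{-2}$ and $f=-4n\xi^{-2}$. By uniqueness it is the solution with $(k,\mu)=(1,0)$. It is defined on $[1,\infty)$, so the same is true for nearby parameters, with $C^1$ dependence.
\end{proof}

We identify a pair $(v,\kappa)$, where $v$ is a real solution of \eqref{lin}, with the point $(v(1),\kappa)\in\R^4$. The solutions of Theorem~\ref{farthm} define a $C^1$ map
\[
 (k,\mu)\longmapsto\big(v(1),\,k-1\big)\in\R^4,
\]
which sends $(1,0)$ to the origin. Its two partial derivatives at $(1,0)$ are solutions of \eqref{lin}. The derivative in $k$ has $\kappa=1$. The derivative in $\mu$ has $\kappa=0$ and is nonzero, because its $m$-component tends to $1$. So they span a plane $\mathcal T\subset\R^4$. Since $P=\xi^{-2}(\re f-2m)$, Theorem~\ref{farthm} shows that
\begin{equation}\label{noosc}
 \text{for every element of $\mathcal T$, $P$ has an asymptotic expansion in powers of $\xi^{-2}$.}
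\end{equation}

A small neighborhood of $(1,0)$ is mapped onto a $C^1$ surface with tangent plane $\mathcal T$ at the origin. Writing this surface as a graph over $\mathcal T$, we obtain the following.

\begin{Lem}\label{mismatch}
Let $\ell:\R^4\to\C$ be a real linear map with kernel $\mathcal T$. There is a $C^1$ complex valued function $F$, defined near $0\in\R^4$, with $F(0)=0$ and $dF(0)=\ell$, which has the following property. If a solution of \eqref{sys} satisfies $F(v(1),k-1)=0$, then it extends to $[1,\infty)$ and is one of the solutions of Theorem~\ref{farthm}.
\end{Lem}

It remains to find $\lambda$ and $k$ for which the near-field solution is a zero of $F$.

\section{Existence of the Profiles}\label{existence}

We use the classical asymptotics of generalized hypergeometric functions \cite[\S16.11(ii)]{NIST}. Suppose that none of $a_1,\dots,a_q$, $b_1,\dots,b_{q+1}$ is a nonpositive integer, and that no two of the $a_l$ differ by an integer. Put $\varsigma=\sum a_l-\sum b_l+\frac12$. Then, as $w\to+\infty$,
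\begin{equation}\label{hyp}
 {}_qF_{q+1}(a;b;-w)=\sum_{l=1}^qw^{-a_l}S_l(1/w)
 +\frac{\prod\Gamma(b_l)}{\sqrt\pi\,\prod\Gamma(a_l)}\,w^{\varsigma/2}\Big[\cos\Big(2\sqrt w+\frac{\pi\varsigma}{2}\Big)+o(1)\Big],
\end{equation}
where the $S_l$ are polynomials, namely sufficiently long partial sums of asymptotic series.

\begin{Lem}\label{trans}
For every complex $B\ne0$ we have $(\re(Bv_\gamma),0)\notin\mathcal T$. Also $(v_0,1)\notin\mathcal T$.
\end{Lem}

\begin{proof}
Formula \eqref{hyp} applies to \eqref{Pg} and \eqref{P0}, with $w=\xi^4/64$. The values of $\varsigma$ are $-1-\frac{n+\gamma}{2}$ and $-1-\frac n2$, respectively. In both cases the algebraic terms contribute a polynomial in $\xi^{-2}$. We obtain
\begin{align*}
 P_\gamma&=\Pi_\gamma(\xi^{-2})+C_\gamma\,\xi^{-n-2}\big[\cos(\xi^2/4+\phi_\gamma)+o(1)\big],\\
 P_0&=\Pi_0(\xi^{-2})+C_0\,\xi^{-n-2}\big[\cos(\xi^2/4+\phi_0)+o(1)\big].
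\end{align*}
Here $\Pi_\gamma$ and $\Pi_0$ are polynomials, $C_\gamma\ne0$, the constants $C_0\ne0$ and $\phi_0$ are real, and $\im\phi_\gamma=-\pi\nu/4\ne0$.

Suppose that one of the pairs in the statement lies in $\mathcal T$. Compare its expansion with \eqref{noosc} and multiply by $\xi^{n+2}$. The periodic function of $\xi^2$ that appears above then equals a finite sum of integer powers of $\xi$, up to $o(1)$. Such a sum, being bounded, has a limit at infinity. The periodic function has mean zero, so it must vanish identically.

For $P_0$ this is impossible. For $\re(BP_\gamma)$, write $\phi_\gamma=\phi'+i\phi''$. The periodic function is
\[
 \re(BC_\gamma)\cosh\phi''\,\cos(\xi^2/4+\phi')+\im(BC_\gamma)\sinh\phi''\,\sin(\xi^2/4+\phi').
\]
Since $\phi''\ne0$, it vanishes identically only if $B=0$.
\end{proof}

By the first statement of the lemma, the pairs $(\re(Bv_\gamma),0)$ form a plane complementary to $\mathcal T$. We can therefore choose $\ell$ in Lemma~\ref{mismatch} so that
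\[
 \ell\big(\re(Bv_\gamma),0\big)=B\qquad\text{for all }B\in\C .
\]
By the second statement, $B_0=\ell(v_0,1)$ is not zero. Write $B_*/B_0=be^{i\theta_0}$ with $b>0$, and replace $\lambda$ by the parameter
\[
 \theta=\theta_0-\nu\log\lambda .
\]
We apply Theorem~\ref{extend} with $K=2b$. For the near-field solution with $k=1+\lambda^{n/2}\hat\kappa$, the function
\[
 \mathcal G(\theta,\hat\kappa)=\frac{F(v(1),k-1)}{B_0\lambda^{n/2}}
\]
is defined and continuous for large $\theta$ and $|\hat\kappa|\le2b$. By \eqref{vone},
\begin{equation}\label{Gasym}
 \mathcal G(\theta,\hat\kappa)=be^{i\theta}+\hat\kappa+o(1)\qquad\text{as }\theta\to\infty,
\end{equation}
uniformly in $\hat\kappa$.

Let $j$ be a large integer, and consider the rectangle $|\theta-j\pi|\le\pi/4$, $|\hat\kappa|\le2b$. By \eqref{Gasym}, $\re\mathcal G$ has opposite signs on the sides $\hat\kappa=\pm2b$, and $\im\mathcal G$ has opposite signs on the sides $\theta=j\pi\pm\pi/4$. The Poincar\'e--Miranda theorem, which is the intermediate value theorem for a rectangle, gives a zero of $\mathcal G$. At this zero, \eqref{Gasym} forces
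\[
 \theta=j\pi+o(1),\qquad \hat\kappa=(-1)^{j+1}b+o(1).
\]
Since $\lambda^{n/2}=e^{n(\theta_0-\theta)/(2\nu)}$ and $n/(2\nu)=\sqrt{(d-2)/(10-d)}$, the corresponding exponents satisfy \eqref{kj}. We have proved the following.

\begin{Thm}\label{matched}
For every large $j$ there are $\lambda_j>0$ and an exponent $k_j$ satisfying \eqref{kj} for which the near-field solution exists on $(0,\infty)$ and is one of the solutions of Theorem~\ref{farthm}.
\end{Thm}

\section{The Profiles at Infinity}\label{infinity}

We now recover $Z$ from the solutions of Theorem~\ref{matched}, and record the properties needed in the next section.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Define
\[
 Y(\xi)=\exp\int_0^\xi G(\eta)\,\frac{d\eta}{\eta},\qquad X=\frac{NY}{k\xi^2}.
\]
Then $Y>0$. By Theorem~\ref{series}, $X$ and $Y$ are analytic functions of $\xi^2$ near the origin. Equation \eqref{sysN} says that $X'=\xi PY$. So \eqref{vars} holds, and \eqref{sysP}, \eqref{sysG} give \eqref{profile}.

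By Theorem~\ref{farthm}, $G-2k=\im f$ has an expansion in powers of $\xi^{-2}$ without constant term. Hence $\xi^{-2k}Y$ has an expansion in powers of $\xi^{-2}$ whose constant term is positive. Since $Z=(i-m/k)Y$, we obtain \eqref{Zexp}. All these expansions can be differentiated any number of times.
\end{proof}

Write $\tau=T-t$, and let $z_{\rm ss}(\tau,x)=\tau^kZ(|x|/\sqrt\tau)$ be the self-similar solution.

\begin{Lem}\label{ss}
The function $z_{\rm ss}$ is smooth on $\{\tau\ge0\}\setminus\{(0,0)\}$, and $z_{\rm ss}(0,x)=\zeta_0|x|^{2k}$. For every multi-index $\alpha$,
\[
 \im z_{\rm ss}\ge c\,(\tau+|x|^2)^k,\qquad |\partial_x^\alpha z_{\rm ss}|\le C_\alpha(\tau+|x|^2)^{k-|\alpha|/2}.
\]
\end{Lem}

\begin{proof}
Smoothness for $\tau>0$ holds because $Z$ is analytic in $\xi^2$ near $0$. By \eqref{Zexp}, the function $\mathcal Z(h)=h^kZ(h^{-1/2})$ extends smoothly to $h=0$, with value $\zeta_0$. For $x\ne0$ we have $z_{\rm ss}=|x|^{2k}\mathcal Z(\tau/|x|^2)$, which gives smoothness up to $\tau=0$. The two bounds are invariant under parabolic scaling, and they hold on the compact set $\{\tau\ge0,\ \tau+|x|^2=1\}$.
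\end{proof}

\begin{Rem}
The next section depends on the absence of oscillation. A term containing $e^{-i|x|^2/(4\tau)}$ would not be smooth up to $\tau=0$ at any $x\ne0$, and a cutoff would then create errors at the singular time.
\end{Rem}

\section{Singular Solutions with Smooth Initial Data}\label{data}

In this section we prove Theorem~\ref{thmB}. We use $\tau=T-t$ as the time variable, so that \eqref{sm} becomes
\begin{equation}\label{back}
 \partial_\tau z=\mathcal P(z):=-i\Delta z+\frac{\nabla z\cdot\nabla z}{\im z}.
\end{equation}

We need the following local theory. Let $s\ge s_0:=d+5$ be an integer, and let $z_0-i\in H^s(M)$ with $\im z_0\ge c>0$. Then \eqref{back} has a unique solution with data $z_0$ such that $z-i\in L^\infty([-\delta,\delta];H^s)$ and $\im z$ is bounded below by a positive constant. The time $\delta$ depends only on $c$ and $\|z_0-i\|_{H^{s_0}}$. This is proved in \cite{DW} for compact K\"ahler targets; see also \cite{McG}. One applies that result to a compact quotient of $\Hy$ and lifts the solution.

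\subsection{An approximate solution}

\begin{Lem}\label{approx}
There are $T_0\in(0,1)$ and a smooth map $\psi:(0,T_0]\times M\to\Hy$ with the following properties.
\begin{enumerate}
\item In a fixed ball around each $a\in\Sigma$, $\psi=z_{\rm ss}(\tau,x-a)$. Away from $\Sigma$, $\psi$ is smooth up to $\tau=0$, where it equals $z_*$. The function $\psi-i$ is supported in a fixed compact set.
\item With $\eta=\im\psi$, we have $c\tau^k\le\eta\le C$, and $|\partial_x^\alpha\psi|\le C_\alpha\tau^{-|\alpha|/2}\eta$ for every $\alpha$.
\item The error $\mathcal E=\partial_\tau\psi-\mathcal P(\psi)$ satisfies $\|\mathcal E(\tau)\|_{H^s}\le C_{s,K}\tau^K$ for all $s$ and $K$.
\end{enumerate}
\end{Lem}

\begin{proof}
On $M\setminus\Sigma$, equation \eqref{back} has a unique formal solution $\sum_{j\ge0}\tau^j\psi_j(x)$ with $\psi_0=z_*$. Each $\psi_j$ is a local differential expression in $z_*$. In particular $\psi_j=0$ for $j\ge1$ on any open set where $z_*=i$.

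Choose $r_0$ so that the balls $B(a,3r_0)$ are disjoint and $z_*=\zeta_0|x-a|^{2k}$ in each of them. By Lemma~\ref{ss} and uniqueness of the formal solution, in the punctured ball the series is the Taylor series of $z_{\rm ss}(\tau,x-a)$ at $\tau=0$. By Borel's lemma there is a smooth function $\tilde\psi$, defined outside the balls $B(a,r_0/2)$, which has this Taylor series at $\tau=0$ and is equal to $i$ outside a compact set.

Let $\chi$ be a cutoff equal to $1$ on $B(a,r_0)$ and supported in $B(a,2r_0)$. Put $\psi=\chi\,z_{\rm ss}(\tau,x-a)+(1-\chi)\tilde\psi$ in $B(a,3r_0)$, and $\psi=\tilde\psi$ outside these balls. Then (1) holds, and $\psi$ has the Taylor series $\sum\tau^j\psi_j$ away from $\Sigma$. The error $\mathcal E$ vanishes in the balls $B(a,r_0)$ and outside a compact set. Elsewhere it is smooth and vanishes to infinite order at $\tau=0$. This proves (3).

Property (2) follows from Lemma~\ref{ss} in the balls $B(a,r_0)$. Outside them it holds for small $T_0$, because $\psi$ is uniformly smooth there and $\im z_*$ is bounded below.
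\end{proof}

\subsection{The energy estimate}

Equation \eqref{back} has derivatives in the nonlinearity. The weight $(\im z)^{-2}$ of the target metric removes the resulting loss.

\begin{Lem}\label{energy}
For every integer $s\ge s_0$ and every sufficiently large $K$ there is $T_{s,K}\in(0,T_0]$ with the following property. If $0<\tau_1<T_{s,K}$, the solution of \eqref{back} with $z(\tau_1)=\psi(\tau_1)$ exists on $[\tau_1,T_{s,K}]$ and satisfies
\begin{equation}\label{boot}
 \|z(\tau)-\psi(\tau)\|_{H^s}\le\tau^K .
\end{equation}
\end{Lem}

\begin{proof}
The data are smooth, so the solution is smooth as long as it exists. Put $w=z-\psi$ and $y=\im z$. We assume \eqref{boot} on an interval starting at $\tau_1$, and improve it. If $K\ge k+2$ and $\tau$ is small, the Sobolev inequality and Lemma~\ref{approx} give
\begin{equation}\label{coef}
 \frac\eta2\le y\le2\eta,\qquad \frac{|\nabla z|^2}{y^2}+\frac{|\nabla^2z|}{y}+\frac{|\partial_\tau y|}{y}\le\frac C\tau ,
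\end{equation}
with $C$ independent of $K$. The bound on $\partial_\tau y$ comes from the equation.

The difference $w$ satisfies
\begin{align*}
 \partial_\tau w=-i\Delta w&+\frac{2\nabla\psi\cdot\nabla w}{\eta}-\frac{\nabla\psi\cdot\nabla\psi}{\eta^2}\im w-\mathcal E\\
 &+\frac{\nabla w\cdot\nabla w}{y}-\frac{2\nabla\psi\cdot\nabla w}{y\eta}\im w+\frac{\nabla\psi\cdot\nabla\psi}{y\eta^2}(\im w)^2 .
\end{align*}
For $|\alpha|\le s$ let $w_\alpha=\partial_x^\alpha w$. Differentiating, and collecting the terms that contain $\nabla w_\alpha$, we get
\begin{equation}\label{walpha}
 \partial_\tau w_\alpha=-i\Delta w_\alpha+\frac2y\nabla z\cdot\nabla w_\alpha+L_\alpha+R_\alpha-\partial_x^\alpha\mathcal E .
\end{equation}
Here $L_\alpha$ contains the remaining terms that are linear in $w$. By Lemma~\ref{approx}(2),
\[
 |L_\alpha|\le C_s\sum_{|\beta|\le|\alpha|}\tau^{-1-(|\alpha|-|\beta|)/2}|w_\beta| .
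\]
Each term of $R_\alpha$ contains at least two factors $w_\beta$ or $\overline{w_\beta}$, and has a coefficient bounded by a negative power of $\tau$. These factors have order at most $s$ each, and total order at most $s+2$. All of them except one of highest order therefore have order at most $s/2+1<s-d/2$, and can be estimated in $L^\infty$. Hence there is $b_s$, independent of $K$, such that
\[
 \|R_\alpha\|_{L^2}\le C_s\tau^{-b_s}\|w\|_{H^s}^2 .
\]

Now multiply \eqref{walpha} by $\overline{w_\alpha}\,y^{-2}$, integrate, and take the real part. Integration by parts gives
\[
 \re\int-i\,\overline{w_\alpha}\,\Delta w_\alpha\,y^{-2}=\re\int-2i\,\overline{w_\alpha}\,\nabla y\cdot\nabla w_\alpha\,y^{-3}.
\]
This cancels the contribution of $i\nabla y$ in $\nabla z=\nabla\re z+i\nabla y$. Thus
\[
 \re\int\overline{w_\alpha}\Big(-i\Delta w_\alpha+\frac2y\nabla z\cdot\nabla w_\alpha\Big)y^{-2}
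 =-\int|w_\alpha|^2\operatorname{div}\big(y^{-3}\nabla\re z\big).
\]
By \eqref{coef}, the right-hand side is at most $C\tau^{-1}\int|w_\alpha|^2y^{-2}$.

Define
\[
 E(\tau)=\sum_{|\alpha|\le s}\tau^{|\alpha|}\int|w_\alpha|^2y^{-2},\qquad\text{so that}\qquad E\ge c\,\tau^s\|w\|_{H^s}^2 .
\]
The terms just computed, the terms $L_\alpha$, and the time derivatives of the weights contribute at most $C_sE/\tau$ to $E'$. By \eqref{boot}, the terms $R_\alpha$ contribute at most
\[
 C_s\,\tau^{-k-b_s}\|w\|_{H^s}^2\sqrt E\le C_s\,\tau^{K-k-b_s-s/2}E .
\]
This is at most $C_sE$ once $K\ge k+b_s+s/2$. By Lemma~\ref{approx}(3), the error term contributes at most $E+C_{s,K}\tau^{2K+s+1}$. Altogether,
\[
 E'\le\frac{C_s}{\tau}E+C_{s,K}\,\tau^{2K+s+1},\qquad E(\tau_1)=0,
\]
where $C_s$ does not depend on $K$.

Take $K$ so large that also $2K+s+1\ge C_s$. Integration gives $E\le C_{s,K}\tau^{2K+s+2}$, and hence $\|w\|_{H^s}\le C'_{s,K}\tau^{K+1}$. For $\tau\le T_{s,K}$, with $T_{s,K}$ small and independent of $\tau_1$, this is at most $\frac12\tau^K$. So \eqref{boot} is improved. It bounds the $H^{s_0}$ norm of $z-i$ from above and $\im z$ from below, and the local theory continues the solution up to $T_{s,K}$.
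\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

Apply Lemma~\ref{energy} with $s=s_0$ and one admissible $K$, and put $T=T_{s_0,K}$. Take a sequence $\tau_j\to0$, and let $z_j$ be the solution on $[\tau_j,T]$ with $z_j(\tau_j)=\psi(\tau_j)$. On each compact subinterval of $(0,T]$, the functions $z_j-i$ are bounded in $H^{s_0}$ and their time derivatives are bounded in $H^{s_0-2}$. A subsequence therefore converges, locally uniformly together with two spatial derivatives, to a solution $z$ of \eqref{back} on $(0,T]$.

Lemma~\ref{energy} applies to the same sequence for every $s\ge s_0$ and every large $K$. Passing to the limit, we get
\begin{equation}\label{final}
 \|z(\tau)-\psi(\tau)\|_{H^s}\le\tau^K\qquad\text{for }0<\tau\le\min(T,T_{s,K}).
\end{equation}
The existence time in the local theory depends only on the $H^{s_0}$ norm and the lower bound for $\im z$. So the $H^s$ regularity in \eqref{final} persists on all of $(0,T]$. By the equation, $z$ is smooth and $z-i$ is continuous in time with values in every $H^s$.

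We return to the variable $t=T-\tau$. Statements (1) and (2) of the theorem follow from \eqref{final} and Lemma~\ref{approx}(1). Since $\eta\ge c\tau^k$, \eqref{final} also gives
\[
 \big\|\nabla z/\im z-\nabla\psi/\eta\big\|_{L^\infty}\to0\qquad\text{as }\tau\to0 .
\]
Outside the balls $B(a,r_0)$, the quantity $|\nabla\psi|/\eta$ is bounded. Inside them it equals $\tau^{-1/2}(|Z'|/Y)(|x-a|/\sqrt\tau)$. By \eqref{Zexp}, the function $|Z'|/Y$ is not identically zero and tends to zero at infinity, so it attains a positive maximum. This proves (3). \qed

\end{document}
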